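# Uniqueness of Cylindrical Tangent Cones over the Lawson–Osserman Cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf C$ be the Lawson–Osserman cone in $\mathbb R^7$ and let $k\ge1$. We prove that if $\mathbf C\times\mathbb R^k$ occurs with multiplicity one as a tangent cone of an area-minimizing current or of a stationary Lipschitz graph, in any codimension, then it is the only tangent cone, and the convergence has a polynomial rate. The same holds at infinity. Nearby singular points of at least the same density lie on a $C^{1,\mu}$ submanifold. The main step shows that blow-ups of area-minimizers at this cylinder solve the thin obstacle problem.

## 1. Introduction

Let $T$ be a minimal variety in $\mathbb R^N$ and $Z$ a singular point of $T$. The rescalings of $T$ at $Z$ subconverge to cones, and a basic question is whether the limit depends on the subsequence. It does not if one limit has multiplicity one and an isolated singularity. This is due to Allard–Almgren [2] under an integrability condition and to Simon [18] in general. The next case is that of a *cylindrical* cone, the product of a regular cone with $\mathbb R^k$. The difficulty is that $T$ need not be a graph over the cone near the spine $\{0\}\times\mathbb R^k$ at any scale.

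For hypersurfaces, Simon [20] proved uniqueness of $C\times\mathbb R$ when $C$ is strictly stable and strictly minimizing in the sense of Hardt–Simon [10], under conditions on the Jacobi fields of $C$. Székelyhidi [22] and Firester–Tsiamis–Wang [8] treated the two minimizing quadratic cones in $\mathbb R^8$, which violate these conditions. All these proofs use tools special to codimension one.

In higher codimension, Simon's decay theorem [19] assumes that the points of high density leave no large gaps along the spine. Collins–Li [4] and Ye [23] proved uniqueness and regularity theorems for special Lagrangians, using harmonic potentials on the submanifold. Non-product examples with cylindrical tangent cones were constructed by Mazzeo–Parker [14].

The Lawson–Osserman cone [12] is
$$\mathbf C=\Big\{\Big(p,\tfrac{\sqrt5}{2}\,\frac{\bar p\,\mathbf i\,p}{|p|}\Big):p\in\mathbb H\Big\}\subset\mathbb H\oplus\operatorname{Im}\mathbb H=\mathbb R^7 .$$
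It is a singular Lipschitz minimal graph of density $\Theta_0=16/9$, and it is area-minimizing [11]. Ding–Zhang [6] determined the nonpositive spectrum of the Jacobi operator of its link $M$. They suggested applying this to uniqueness and local structure at points with tangent cone $\mathbf C\times\mathbb R$. We carry this out for every dimension of the spine.

Let $n=4+k$ and $\mathbf C_0=\mathbf C\times\mathbb R^k\subset\mathbb R^N$, where $N\ge 7+k$ is arbitrary. We consider integer rectifiable $n$-currents $T$ without boundary, of either of two types:

- **(a)** $T$ is locally area-minimizing in a smooth submanifold of $\mathbb R^N$.
- **(b)** $T$ has bounded generalized mean curvature, and its regular part is spin.

By Nash's theorem, (a) covers minimizers in any Riemannian manifold. Every stationary Lipschitz graph is of type (b), since its regular part is parallelizable. We do not assume that $T$ is calibrated, and we assume nothing about its singular set. Tangent cones are taken in the sense of varifolds.

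Let $\lambda_*$ be the first positive eigenvalue of the Jacobi operator of $M$, and put $\mu_*=\sqrt{4+\lambda_*}-2$. Then $0<\mu_*\le\frac12$ (Lemma 2.1).

**Theorem 1.1.** *Let $T$ be of type (a) or (b). If $\mathbf C\times\mathbb R^k$ with multiplicity one is a tangent cone of $T$ at $Z$, then it is the only tangent cone at $Z$. For every $\mu\in(0,\mu_*)$,*
$$t^{-n-2}\int_{B_t(Z)}\operatorname{dist}^2(X,Z+\mathbf C_0)\,d\|T\|=O(t^{2\mu})\qquad\text{as }t\to0 .$$

**Theorem 1.2.** *In the setting of Theorem 1.1, the points near $Z$ at which $T$ has density at least $16/9$ lie on a $k$-dimensional $C^{1,\mu}$ submanifold. At each of them the tangent cone is unique and is a rotation of $\mathbf C_0$.*

**Theorem 1.3.** *Let $T$ be a stationary cycle in $\mathbb R^N$ which is area-minimizing or has spin regular part. If $\mathbf C_0$ with multiplicity one is a tangent cone of $T$ at infinity, then it is the only one. For every $\mu'\in(0,\frac12)$,*
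$$t^{-n-2}\int_{B_t}\operatorname{dist}^2(X,\mathbf C_0)\,d\|T\|=O(t^{-2\mu'})\qquad\text{as }t\to\infty .$$

The integrability of $\mathbf C$ is not enough for these results. The first eigenfunction $\nu$ of $M$ gives two Jacobi fields on $\mathbf C$, namely $r^{-1/2}\nu$ and $r^{-3/2}\nu$, and both are square integrable at the vertex. The first describes the entire minimal graph of Ding–Yuan [7]. The second describes the area-minimizing smoothing of Harvey–Lawson [11]. Thus the analogue of strict minimality fails for $\mathbf C$.

On $\mathbf C_0$, with coordinate $y\in\mathbb R^k$, the field $r^{-3/2}v(r,y)\nu$ is a Jacobi field exactly when $v$ is harmonic in the half-space $\{r>0\}$. So every harmonic $v$ of degree $5/2$, such as $\operatorname{Re}(y_1+\sqrt{-1}\,r)^{5/2}$, gives a Jacobi field of degree one that does not come from a rotation. We exclude these fields by finding the boundary condition that $v$ inherits from the nonlinear problem. Blow-up sequences are defined in §4.

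**Theorem 1.4.** *Let $r^{-3/2}v\,\nu$ be the $\nu$-component of the blow-up of a sequence $T_j\to\mathbf C_0$. Then $v$ is locally $H^1$ up to $\{r=0\}$. If the $T_j$ satisfy the minimizing condition (M) of §2, then $v$ solves the thin obstacle problem*
$$\Delta v=0\ \text{ for }r>0,\qquad v\ge0,\quad \partial_rv\le0,\quad v\,\partial_rv=0\ \text{ for }r=0 .$$
*If the $T_j$ have spin regular parts, then $v=0$ for $r=0$.*

Franceschini–Savin [9] proved that the thin obstacle problem has no homogeneous solution of degree in $(2,3)$, in any dimension. The critical degree $5/2$ lies in this gap.

The proof has three ingredients.

1. A pointwise inequality, built from the coassociative calibration and the symmetries of $\mathbf C$, prevents the excess from concentrating at the spine (§§3–4). It replaces the barriers used in codimension one.
2. A second blow-up shows that, at almost every point where $v(0,y)\ne0$, a Harvey–Lawson neck forms at a smaller scale. This forces $v(0,y)>0$ there (§5).
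3. Competitors which shrink the existing necks and insert new ones give the variational inequality (§6).

The theorems then follow from a three-ball argument in the manner of [18, 22] (§7).

**Remark 1.5.** We do not prove Theorem 1.1 for all stationary integral varifolds. Orientation is used through the calibration. For a general stationary cycle our argument still gives $v\ge0$ on $\{r=0\}$, but the inequality $\partial_rv\le0$ requires competitors.

## 2. Notation and Preliminaries

### 2.1. Currents and excess

Write $X=(x,y)\in\mathbb R^m\times\mathbb R^k=\mathbb R^N$ and $r=|x|$, with
$$x=(p,q,z)\in\mathbb H\oplus\operatorname{Im}\mathbb H\oplus\mathbb R^{m-7}.$$
We also regard $x$ as a vector field. Put $d=\operatorname{dist}(\cdot,\mathbf C_0)$, so that $d\le r$. Let $B_t^+=\{(r,y):r>0,\ r^2+|y|^2<t^2\}$, with flat face $B_t'=\{|y|<t\}$. We refer to [17] for currents and varifolds.

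A *$\Lambda$-cycle* in a ball $B$ is an integer rectifiable $n$-current $T$ with $\partial T=0$ in $B$ and generalized mean curvature bounded by $\Lambda$. It is *admissible* if one of the following holds.

- **(M)** $\|T\|(W)\le(1+\Lambda\operatorname{diam}W)\|T'\|(W)$ for every ball $W\Subset B$ and every integer rectifiable cycle $T'$ with $\operatorname{spt}(T-T')\Subset W$.
- **(S)** The regular part of $T$ is spin.

A current of type (a) satisfies (M) in small balls, as one sees by projecting $T'$ onto the ambient manifold. The dilation $T_t$ of $T$ by the factor $1/t$ is a $t\Lambda$-cycle, and admissibility is preserved. Define
$$E(T,t)^2=t^{-n-2}\int_{B_t}d^2\,d\|T\|,\qquad \mathbf E(T,t)=\min_{Q\in O(N)}E(Q_\#T,t),\qquad\Theta_T(t)=\frac{\|T\|(B_t)}{\omega_nt^n}.$$
Multiplicity one is expressed by the condition
$$\Theta_T(1)\le\tfrac32\Theta_0,\qquad \Theta_T(\tfrac12)\ge\tfrac12\Theta_0. \tag{2.1}$$
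We use two standard facts.

**(F1)** Suppose the $\Lambda_j$-cycles $T_j$ satisfy (2.1) and $\Lambda_j+E(T_j,1)\to0$. The compactness and constancy theorems give $\|T_j\|\to\|\mathbf C_0\|$ in $B_1$. By Allard's theorem [1], on compact subsets of $B_1\cap\{r>0\}$ the current $T_j$ is eventually the multiplicity one normal graph of a section $u_j$ over $\mathbf C_0$. There $\|u_j\|_{C^{1,1/2}}\le C(E(T_j,1)+\Lambda_j)$. In particular a subsequence converges to $\pm\mathbf C_0$.

**(F2)** Let $T$ satisfy (2.1), and let $\mathbf C_1$ be a congruent copy of $\mathbf C_0$ whose spine meets $B_{1/2}$. Let $E_i$ be the $L^2(\|T\|\llcorner B_1)$ norm of the distance to $\mathbf C_i$. If $\Lambda,E_0,E_1$ are small, then $\mathbf C_1$ is the image of $\mathbf C_0$ under a rigid motion within $C(E_0+E_1)$ of the identity.

Indeed, (F1) shows that $\mathbf C_1$ is near $\mathbf C_0$, and that their $L^2$ distance on a fixed regular piece is at most $C(E_0+E_1)$. This distance is locally comparable to the distance in the manifold of congruent copies, because a Killing field tangent to an open piece of $\mathbf C_0$ is tangent everywhere.

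### 2.2. Coassociative geometry

Let $\phi$ and $\psi$ be the associative and coassociative forms of $\mathbb R^7$, pulled back to $\mathbb R^N$. We recall the following from [11, Chapter IV] and [15].

- The coassociative planes, where $\psi=1$, form an 8-dimensional submanifold of the 12-dimensional Grassmannian. Along it the Hessian of $1-\psi$ has rank four.
- If $\tau$ is coassociative, then $\phi|_\tau=0$. For a universal sign $\varsigma$ and every $e\in\mathbb R^7$, we have $(\iota_e\phi\wedge\iota_e\phi)(\tau)=2\varsigma|e^\perp|^2$ and $\big|\iota_e\phi|_\tau\big|\le C|e^\perp|$.
- A coassociative $\tau$ is determined by any oriented 3-plane $\sigma\subset\tau$, through $\tau=\sigma\wedge\psi(\sigma,\cdot)^\sharp$.

The forms $\phi,\psi$ and the cone $\mathbf C$ are invariant under the compact group $G$ of maps
$$(p,q,z)\mapsto(e^{\mathbf it}pa,\ \bar aqa,\ \pm z),\qquad t\in\mathbb R,\quad a\in\mathrm{Sp}(1).$$
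Let $K_1,K_2,K_3$ be the Killing fields generating the $\mathrm{Sp}(1)$ action. The 2-forms $\omega_i=\iota_{K_i}\phi$ are closed and have linear coefficients. Both $\omega_i$ and $\iota_x\omega_i$ restrict to zero on $\mathbf C_0$.

Define
$$\rho=c_0|q|^{1/2}\big(4|q|^2-5|p|^2\big),$$
with $c_0>0$ chosen so that $|\nabla\rho|=r^{3/2}$ on $\mathbf C$. On $\mathbf C$ put
$$\nu=\nabla\rho/|\nabla\rho|,\qquad \mathfrak n=r^{-3/2}\nu .$$
The field $\nu$ is $-e_4$ in the notation of [6]. Every $G$-invariant normal field on $\mathbf C$ is a multiple of $\nu$, since the isotropy group fixes no normal vector orthogonal to $\nu$.

On $\Omega=\{p\ne0,\ q\ne0\}\subset\mathbb R^m$ consider the submersion
$$\pi=\Big(\rho,\ \frac{pq\bar p}{|p|^2|q|},\ z\Big).$$
Its fibres, which we call *leaves*, are connected and $\mathrm{Sp}(1)$-invariant. They are coassociative by [11, Theorem IV.3.2]. Write $\Sigma_b=\pi^{-1}(b,\mathbf i,0)$. Then $\Sigma_0=\mathbf C\setminus\{0\}$, and we orient $\mathbf C$ by $\psi$. For $b<0$, the leaf $\Sigma_b$ has a second end, asymptotic to $\mathbb H\times\{0\}$.

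For $b>0$, the closure of $\Sigma_b$ is $b^{2/5}\mathbf H$, where $\mathbf H$ is the smooth Harvey–Lawson submanifold. Outside a compact set, $\mathbf H$ is the graph over $\mathbf C$ of $\mathfrak n+O(r^{-4})$, with the corresponding derivative bounds. It is a plane bundle over $S^2$ whose circle bundle is $S^3$. So its zero section has self-intersection $\pm1$, and no neighbourhood of the zero section is spin.

### 2.3. Jacobi fields on the cylinder

Let $\mathcal J$ be the Jacobi operator of $M\subset\mathbb S^{m-1}$, with eigenvalues defined by $\mathcal JY=-\lambda Y$.

**Lemma 2.1** (Ding–Zhang). *The first four eigenvalues of $\mathcal J$ are $-\frac{15}4,-3,0,\lambda_*$, and $\lambda_*\le\frac94$. The first eigenspace is spanned by $\nu$. The second consists of the normal parts of constant vectors, and the third of the normal parts of Killing fields.*

*Proof.* For $m=7$ this is [6, Theorem 1.1 and Remark 1.2], and $\frac94$ is an eigenvalue by [6, §5, Case III]. In each further direction $\mathcal J$ acts as $\Delta_M+3$. By [6, Lemma 3.1 and §5], the eigenvalues of $-\Delta_M$ are $\frac38\big(j(j+2)+5(j-2l)^2\big)$ for $0\le l\le j$, each with multiplicity $j+1$. These are $0$, then $3$ with multiplicity seven, then numbers at least $\frac{15}2$. The seven coordinate functions therefore span the eigenspace of $3$. ∎

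The Jacobi operator of $\mathbf C_0$ is
$$L=\partial_r^2+\tfrac3r\partial_r+r^{-2}(\mathcal J-3)+\Delta_y .$$
An eigenvalue $\lambda$ gives the indicial roots $-1\pm\sqrt{4+\lambda}$.

**Lemma 2.2.** *Let $w\in L^2(\mathbf C_0\cap B_1)$ satisfy $Lw=0$ for $r>0$. Write $w=v(r,y)\mathfrak n+w'$, where $w'$ is orthogonal to $\nu$ on each copy of $M$. Then:*

1. *$v$ is harmonic in $B_1^+$.*
2. *$w'$ is a sum of homogeneous Jacobi fields of degree $0$, $1$, or at least $1+\mu_*$, which are mutually orthogonal on every $B_t$. The possible terms of degree one are exactly the fields $(AX)^\perp$ with $A\in\mathfrak{so}(N)$.*
3. *$|w'|+r|\nabla w'|$ is bounded on $\mathbf C_0\cap B_R$ for each $R<1$.*

*Proof.* Direct computation gives $L(v\mathfrak n)=(\Delta v)\mathfrak n$, which proves (1).

Let $Y$ be any other eigenfunction, with larger indicial root $\gamma\ge0$. Write the $Y$-component of $w$ as $r^\gamma h(r,y)Y$. Then
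$$\operatorname{div}(r^\ell\nabla h)=0,\qquad \int h^2r^\ell<\infty,\qquad \ell=3+2\gamma\ge3 .$$
Mollify $h$ in $y$. For fixed $y$, both $h$ and $\Delta_yh$ then lie in $L^2(r^\ell dr)$, and the equation gives $r^\ell h_r=c+O(r^{(\ell+1)/2})$. If $c\neq0$, then $h\sim r^{1-\ell}$, which is not in $L^2(r^\ell dr)$. So $c=0$, and Green's identity against a polynomial solution $P(r^2,y)$ has no boundary term at $r=0$.

The homogeneous polynomial solutions are complete in the weighted $L^2$ space of each hemisphere [21, §3]. Green's identity shows that the component of $h$ along a solution of degree $j$ is homogeneous of degree $j$. This persists when the mollification is removed.

Thus $w'$ is an orthogonal sum of terms of degree $\gamma+j$, where $\gamma\in\{0,1\}$ or $\gamma\ge1+\mu_*$. The terms of degree one are $y_i\,e^\perp$ with $e\in\mathbb R^m$, and $(Ax)^\perp$ with $A\in\mathfrak{so}(m)$. This proves (2).

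Applying (2) at other points of the spine gives $\int_{B_t(0,y)}|w'|^2\le C_Rt^n$ for $|y|\le R$ and small $t$. Interior estimates give (3). ∎

## 3. Inequalities from the calibration

Let $dy=dy^1\wedge\dots\wedge dy^k$, let $e_y$ be the dual $k$-vector, and put $\Phi=\psi\wedge dy$. Split a unit simple $n$-vector as $\xi=\xi_0+\xi'$, where $\xi_0\in\Lambda^4\mathbb R^m\wedge e_y$ and $\xi'$ is orthogonal to this space. The vector $\xi_0$ is simple, so $|\Phi(\xi)|\le|\xi_0|\le1$. Put
$$\delta=\delta(\xi)=\sqrt{1-\Phi(\xi)},\qquad \mathcal D(T;U)=\int_U\delta(\vec T)^2\,d\|T\| .$$
We call $\mathcal D$ the *deficit*. Note that $|\xi'|^2\le2\delta^2$.

In the same way, the projection of $\xi$ to $\Lambda^4\mathbb R^7\wedge e_y$ is simple and lies within $\sqrt2\,\delta$ of $\xi$. The nondegeneracy of $1-\psi$ then gives a coassociative plane $\tau$ with
$$|\xi-\xi_*|\le C\delta,\qquad \xi_*=\tau\wedge e_y. \tag{3.1}$$
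The symbols $\top$ and $\perp$ refer to $\xi$, and $\perp_*$ refers to $\xi_*$.

Fix a small $\eta>0$. Choose a smooth, concave, nondecreasing function $\varphi$ with $\varphi(s)=s$ near $0$ and $\varphi$ constant for $s\ge\eta^2$. Define
$$g=r^2\varphi(d^2/r^2),\qquad \Psi=\varsigma\sum_i\omega_i\wedge\omega_i\wedge dy .$$
Then $g$ is comparable to $d^2$, and $d(\iota_x\Psi)=6\Psi$.

Where $d<\eta r$, put $\mathsf e^2=d^2+r^2|P_\xi-P_X|^2$. Here $P_\xi$ is the projection onto $\xi$, and $P_X$ is the projection onto the tangent space of $\mathbf C_0$ at the point nearest to $X$. Elsewhere put $\mathsf e=r$.

**Lemma 3.1.** *If $\eta$ is small, there are $A,c,C>0$ such that, for all $X$ with $r>0$ and all $\xi$,*
$$\operatorname{div}_\xi(gx)+A\Psi(\xi)\ge c\,d^2-Cr^2\delta^2, \tag{3.2}$$
$$r^2\operatorname{div}_\xi\nabla g\ge c\,\mathsf e^2-Cd^2, \tag{3.3}$$
$$|x^\perp|\le C\mathsf e,\qquad r|(\nabla g)^\top|\le Cd\,\mathsf e,\qquad\big|(\iota_x\Psi)|_\xi\big|\le Cr\,\mathsf e^2. \tag{3.4}$$

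*Proof.* Put $W=\sum_i|K_i^{\perp_*}|+r\delta$. Choose oriented orthonormal bases of $\xi$ and $\xi_*$ within $C\delta$ of each other. In these bases the restrictions of $\omega_i$ differ by $O(r\delta)$, and those of $dy$ differ by $O(\delta)$. By §2.2,
$$\Psi(\xi)=2\sum_i|K_i^{\perp_*}|^2+O(r\delta W).$$
Hence
$$\Psi(\xi)\ge cW^2-Cr^2\delta^2. \tag{3.5}$$

We claim that
$$|x^\perp|\le\tfrac{11}4d+CW\qquad\text{where }d\le\eta r. \tag{3.6}$$
The 3-plane spanned by the $K_i$ is within $CW/r$ of a 3-plane contained in $\tau$. It lies in the tangent plane of the leaf through $x$. A coassociative plane is determined by any 3-plane in it, in a Lipschitz way. So $\tau$ is within $CW/r$ of the tangent plane of the leaf.

Now $\rho$ has degree $5/2$, and $\nabla\rho$ is a combination of $(p,0,0)$ and $(0,q,0)$, which preserve the last two components of $\pi$. Therefore the component of $x$ normal to the leaf is
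$$\tfrac52\,\rho\,\frac{\nabla\rho}{|\nabla\rho|^2}+z .$$
For small $\eta$ we have $|\rho|/|\nabla\rho|\le\frac{11}{10}\operatorname{dist}((p,q),\mathbf C)$. This proves (3.6).

With $s=d^2/r^2$ we have $\nabla g=2(\varphi-s\varphi')x+2\varphi'd\,\nabla d$. Concavity gives $0\le s\varphi'\le\varphi$. Also $\nabla d\cdot x=d$ and $\operatorname{div}_\xi x\ge4$. Since $\varphi'=0$ where $d\ge\eta r$, (3.6) gives
$$\operatorname{div}_\xi(gx)\ge4g+2\varphi'd\,(d-|x^\perp|)\ge4g-\tfrac72g-CdW .$$
Together with (3.5), this proves (3.2).

Outside a conical neighbourhood of $\mathbf C_0$ we have $d\ge cr$, and (3.3)–(3.4) follow from homogeneity. Near $\mathbf C_0$ we have $g=d^2$. There the Hessian of $\frac12d^2$ is $I-P_X$ plus a tangential form of size $O(d/r)$. The trace of that form is $O(d^2/r^2)$, because $\mathbf C_0$ is minimal. Hence
$$\operatorname{div}_\xi\nabla\tfrac12d^2\ge\tfrac12|P_\xi-P_X|^2-C\tfrac dr|P_\xi-P_X|-C\tfrac{d^2}{r^2},$$
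which gives (3.3).

The first two bounds in (3.4) hold because $x$ is tangent to $\mathbf C_0$ and $\nabla d$ is normal to it. The third holds because $\omega_i$ and $\iota_x\omega_i$ vanish on $\mathbf C_0$, so that their restrictions to $\xi$ are $O(\mathsf e)$ and $O(r\mathsf e)$. ∎

The next lemma also holds for $k=0$.

**Lemma 3.2.** *For a $\Lambda$-cycle $T$ and $0\le f\in C_c^1$, with integrals against $\|T\|$,*
$$4\int f\delta^2\le\int|df(x)|\,\delta^2+C\int|\nabla f|\,|x^\perp|\,\delta+\Lambda\int fr .$$

*Proof.* We have $\operatorname{div}_\xi(fx)\ge4f+df(x^\top)$ and
$$d(f\iota_x\Phi)(\xi)=\big(4f+df(x^\top)\big)\Phi(\xi)+\Phi(x^\perp\wedge\iota_{df}\xi).$$
For unit vectors $e\in\xi$ and $e'\perp\xi$, the vector $\cos t\,\xi+\sin t\,e'\wedge\iota_e\xi$ is simple and of unit length. Hence $\Phi(e'\wedge\iota_e\xi)^2\le1-\Phi(\xi)^2\le2\delta^2$.

Subtract the two expressions and integrate, using the first variation formula and $\partial T=0$. Finally write $df(x^\top)=df(x)-df(x^\perp)$. ∎

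**Lemma 3.3.** *Let $s:\mathbb R^k\to[0,1]$ be smooth and $F_s(x,y)=(s(y)x,y)$. With $\varpi=|\nabla s|\,(|x^\perp|+\sqrt2\,r\delta)$,*
$$|F_{s*}\xi|-\Phi(F_{s*}\xi)\le s^4\big(\delta^2+\sqrt2\,\delta\varpi+\tfrac12\varpi^2\big).$$

*Proof.* Let $D$ be the linear map $(\dot x,\dot y)\mapsto(s\dot x,\dot y)$. Then $F_{s*}\xi=D\xi+x\wedge D(\iota_{ds}\xi)$. Every component of $\xi$ and of $\iota_{ds}\xi$ has at least four factors in $\mathbb R^m$, and $|x\wedge\xi_0|\le|x\wedge\xi|=|x^\perp|$. Thus
$$F_{s*}\xi=s^4(\xi_0+\xi''),$$
where $\xi''$ is orthogonal to $\Lambda^4\mathbb R^m\wedge e_y$ and $|\xi''|\le|\xi'|+\varpi$. So $\Phi(F_{s*}\xi)=s^4\Phi(\xi)$ and $|F_{s*}\xi|\le s^4(1+2|\xi'|\varpi+\varpi^2)^{1/2}$. ∎

## 4. Non-concentration at the spine

A *blow-up sequence* consists of $\Lambda_j$-cycles $T_j$ in $B_1$ and positive numbers $E_j\to0$ such that
$$T_j\to\mathbf C_0,\qquad\|T_j\|\to\|\mathbf C_0\|,\qquad E(T_j,1)\le CE_j,\qquad\Lambda_j=o(E_j^2).$$
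As in (F1), after passing to a subsequence, $u_j/E_j$ converges in $C^1_{\rm loc}$ on $\{r>0\}$ to a Jacobi field $w\in L^2(\mathbf C_0\cap B_1)$. We call $w$ the *blow-up*. The same definition applies in other balls.

**Proposition 4.1.** *There is $\alpha>0$ such that, for every blow-up sequence, every $R<1$ and all large $j$,*
$$\mathcal D(T_j;B_R)+\int_{B_R}r^{-\alpha}\mathsf e^2\,d\|T_j\|\le C_RE_j^2 .$$

*Proof.* All integrals are against $\|T_j\|$. Let $\zeta\in C_c^\infty(B_1)$, $\alpha\in[0,1]$ and $f=\zeta^2r^{-\alpha}$. Since $\mathsf e\le Cr$, all the integrals below are finite. The test fields and forms are $C^1$ across the spine.

Use the field $fr^2\nabla g$ in the first variation formula. By (3.3), (3.4) and the Cauchy–Schwarz inequality,
$$\int f\mathsf e^2\le C\int fd^2+C_\zeta E_j^2, \tag{4.1}$$
where $C$ is independent of $\zeta$ and $\alpha$. Taking $\alpha=0$ gives $\int_{B_R}\mathsf e^2\le C_RE_j^2$ for every $R<1$.

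Next apply Lemma 3.2 to $\zeta^2$, where $\zeta=1$ on $B_R$ and $\zeta$ is independent of $x$ near the spine. The first term on the right is then supported in the graphical region, so it is $O(E_j^2)$. The second term is handled by $|x^\perp|\le C\mathsf e$ and Cauchy–Schwarz. This gives $\mathcal D(T_j;B_R)\le C_RE_j^2$.

Finally, add the first variation formula for $fgx$ to $\frac A6$ times the identity $T_j\big(d(f\iota_x\Psi)\big)=0$. By (3.2) and (3.4),
$$\int fd^2\le C\int fr^2\delta^2+C\int r|\nabla f|\,\mathsf e^2+C_\zeta\Lambda_j\le C\alpha\int f\mathsf e^2+C_\zeta E_j^2 .$$
For small $\alpha$, this and (4.1) give the result. ∎

Define $E(w,t)^2=t^{-n-2}\int_{\mathbf C_0\cap B_t}|w|^2$, and let $\mathbf E(w,t)$ be the minimum of $E(w-(AX)^\perp,t)$ over $A\in\mathfrak{so}(N)$. Then $E(w,1)\le\liminf E(T_j,1)/E_j$, and for $t<1$
$$E(T_j,t)/E_j\to E(w,t),\qquad \mathbf E(T_j,t)/E_j\to\mathbf E(w,t). \tag{4.2}$$
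The first limit follows from Proposition 4.1. For the second, rotate $T_j$ by $\exp(-E_jA_j)$ with $A_j\to A$. This gives a blow-up sequence with blow-up $w-(AX)^\perp$. By (F2), the optimal rotations have this form, up to symmetries of $\mathbf C_0$ and a subsequence.

The deficit of a normal graph $u$ has density
$$\mathcal Q(u)+O\big((|u|/r+|\nabla u|)^3\big)$$
with respect to the volume of $\mathbf C_0$. Here $\mathcal Q$ is a nonnegative $G$-invariant quadratic form in $(u/r,\nabla u)$; compare [5].

For $u=f(r,y)\nu$, the form $\mathcal Q$ is $\frac12|\nabla f|^2$ plus multiples of $ff_r/r$ and $f^2/r^2$. It vanishes for $u=\mathfrak n$, because the leaves are calibrated. Being nonnegative, it must equal $\frac12\big(f_r+\frac{3f}{2r}\big)^2+\frac12|\nabla_yf|^2$. Averaging over $G$ removes the cross term with $w'$. Hence, on $G$-invariant regions,
$$\int\mathcal Q(v\mathfrak n+w')=\frac{|M|}2\int|\nabla v|^2\,dr\,dy+\int\mathcal Q(w'). \tag{4.3}$$

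Proposition 4.1 now shows that $v\in H^1(B_R^+)$ for every $R<1$. We denote its trace on $\{r=0\}$ by $b(y)$.

## 5. Fast decay and the sign of the trace

We first identify the cycles that have the faster of the two decay rates in [6, Theorem 1.5]. For smooth coassociative submanifolds, a related inheritance of symmetry appears in Lotay [13, §9].

**Proposition 5.1.** *Let $S$ be a stationary integral 4-cycle in $\mathbb R^m$. Suppose that, outside a compact set, $S$ is the oriented multiplicity one graph over $\mathbf C$ of a section $u$ with $|u|+r|\nabla u|=O(r^{-1/2-\kappa})$ for some $\kappa>0$. Then $S$ is $\mathbf C$ or a dilation of $\mathbf H$.*

*Proof.* The minimal surface system and elliptic estimates give $r^2Lu=O(r^{-2-2\kappa})$. The only indicial root in $(-2,-\frac12)$ is $-\frac32$. Separation of variables, as in [6, §7], gives a constant $b$ such that
$$u=b\,\mathfrak n+O(r^{-2+\epsilon})\qquad\text{for every }\epsilon>0,$$
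with the corresponding derivative bounds. Lemma 3.2, with a cutoff at radius $R$, gives $\mathcal D(S;B_R)=O(R^{-1})$. Thus $S$ is calibrated by $\psi$.

Fix $i$ and put $F(R)=\int_{B_R}|K_i^\perp|^2\,d\|S\|$. The graph of $b\,\mathfrak n$ is $G$-invariant. So $|K_i^\perp|=O(r^{-2+\epsilon})$, and $F(R)=O(R^{2\epsilon})$.

For large $R$ let $S_R=S\cap\partial B_R$. By §2.2 and Stokes' theorem,
$$2F(R)=\Big|\int_{S_R}\vartheta\wedge\omega_i\Big|,$$
where $\vartheta$ is a primitive of $\omega_i$. The integral is the same for every primitive of $\omega_i|_{S_R}$. Since $R^{-1}S_R\to M$ smoothly, Hodge theory provides one with $\|\vartheta\|_{L^2(S_R)}\le CR\|\omega_i\|_{L^2(S_R)}$. Therefore
$$F(R)\le CR\,F'(R).$$
If $F\not\equiv0$, it grows like a fixed positive power of $R$, which is impossible. So all the $K_i$ are tangent to $S$ almost everywhere.

It follows that, almost everywhere in $\Omega$, the tangent plane of $S$ is that of a leaf. Thus the end of $S$ lies in $\Sigma_b$, and $S\llcorner(f\circ\pi)$ is a cycle in $\Omega$ for every smooth $f$. Let $f$ decrease to the indicator function of $(b,\mathbf i,0)$. The constancy theorem shows that $S\llcorner\Sigma_b$ is the whole leaf, with multiplicity one.

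This excludes $b<0$, since $S$ has only one end. For $b\ge0$, what remains of $S$ after removing the leaf is a compactly supported calibrated cycle, hence zero. ∎

Fix a continuous function $\chi_0(r,y)\ge0$, not identically zero, with compact support in $B_1^+$. Put
$$I(T)=\int\chi_0\,\rho\,d\|T\| .$$
For a blow-up sequence with $v\equiv b$ constant, and for $t\le 1$, we have $I((T_j)_t)/E_j\to c_t\,b$ with $c_t>0$. Say that $T$ has property $P_\pm$ if
$$T\text{ satisfies (2.1)},\qquad E(T,\tfrac12)\ge2^{9/4}E(T,1)>0,\qquad\pm I(T)>0 .$$

**Lemma 5.2.** *There is $\eta_0>0$ with the following property. If a $\Lambda$-cycle $T$ in $B_1$ has $P_\pm$, and*
$$E(T,1)\le\eta_0,\qquad\mathcal D(T;B_1)+\Lambda\le\eta_0E(T,1)^2,$$
*then $T_{1/2}$ has $P_\pm$.*

*Proof.* Otherwise we obtain a blow-up sequence of counterexamples with $E_j=E(T_j,1)$ and deficit $o(E_j^2)$. By (4.3), $v$ is a constant $b$. By Lemma 2.2,
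$$E(w,t)^2=c\,b^2t^{-5}+\sum_{\gamma\ge0}c_\gamma t^{2\gamma-2},\qquad c>0,\quad c_\gamma\ge0 .$$
By (4.2), $E(w,\frac12)\ge2^{9/4}\ge2^{9/4}E(w,1)$. This forces $b\ne0$, and the sign of $I(T_j)$ gives $\pm b>0$.

The function $\log E(w,t)$ is convex in $\log t$. It is strictly convex unless $E(w,t)$ is a multiple of $t^{-5/2}$. In both cases $E(w,\frac14)>2^{9/4}E(w,\frac12)$. So $(T_j)_{1/2}$ has $P_\pm$ for large $j$, a contradiction. ∎

**Proposition 5.3.** *For every blow-up sequence, $b\ge0$ almost everywhere. If the $T_j$ satisfy (S), then $b=0$.*

*Proof.* **Step 1: reduction to a constant.** Let $\mathfrak m$ be a subsequential weak limit of the measures $E_j^{-2}\mathcal D(T_j;\cdot)$. For almost every $y_0\in B_1'$, as $t\to0$,
$$\mathfrak m\big(\overline B_t(0,y_0)\big)=O(t^k),\qquad\int_{B_t^+(y_0)}|v-b(y_0)|^2=o(t^{k+1}).$$
Suppose $\pm b(y_0)>0$ at such a point. Rescale $T_j$ at $(0,y_0)$ by $1/t$, and use the normalization $E_jt^{-5/2}$. The blow-up becomes $t^{3/2}w(tx,y_0+ty)$. Since $w'$ is bounded, this tends to $b(y_0)\mathfrak n$ in $L^2_{\rm loc}$ as $t\to0$. The normalized deficit is $O(t)$.

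A diagonal argument gives a new blow-up sequence in $B_2$, still denoted $T_j,E_j$, with blow-up $b(y_0)\mathfrak n$ and $\mathcal D(T_j;B_2)=o(E_j^2)$.

Push the deficit forward to $\mathbb R^k$ and apply the weak $L^1$ inequality for the maximal function. After translating $T_j$ along the spine by at most $\frac12$, we obtain $\epsilon_j\to0$ such that
$$\mathcal D(T_j;B_t)\le\epsilon_jE(T_j,1)^2\,t^k\quad(0<t\le1),\qquad\Lambda_j\le\epsilon_jE(T_j,1)^2. \tag{5.1}$$
For large $j$, the current $T_j$ has $P_\pm$.

**Step 2: descent to the scale of the neck.** Let $t=2^{-i}$. If $P_\pm$ holds at all larger dyadic scales, then $E(T_j,t)\ge t^{-9/4}E(T_j,1)$. By (5.1),
$$t^{-n}\mathcal D(T_j;B_t)+t\Lambda_j\le2\epsilon_jE(T_j,1)^2t^{-4}\le2\epsilon_jE(T_j,t)^2 .$$
So Lemma 5.2 can be iterated up to the first dyadic scale $t_j$ with $E(T_j,t_j/2)>\eta_0$. We have $t_j\to0$ and $c\eta_0\le E(T_j,t_j)\le\eta_0$.

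By (2.1) and compactness, the currents $(T_j)_{t_j}$ subconverge to an integral cycle $T_\infty$ in $\mathbb R^N$. By (5.1), their deficits in $B_R$ are at most $\epsilon_j\eta_0^2R^k$. Hence the mass measures converge as well, and $T_\infty$ is calibrated by $\Phi$.

The directions $y_i$ are then tangent to $T_\infty$ almost everywhere. So $T_\infty=S\times\mathbb R^k$, where $S$ is calibrated by $\psi$. Moreover (2.1) holds at every scale $2^i\ge1$, and
$$E(T_\infty,2^i)\le2^{-9i/4}\eta_0,\qquad E(T_\infty,1)>0,\qquad\pm I(T_\infty)\ge0 .$$

By (F1), $S$ satisfies the hypothesis of Proposition 5.1 with decay $r^{-5/4}$. Since $S\ne\mathbf C$, it is a dilation of $\mathbf H$. On such a dilation $\rho$ is a positive constant. Taking $\eta_0$ small, we have $\int\chi_0\,d\|T_\infty\|>0$ by (F1), so $I(T_\infty)>0$. The sign must therefore be $+$, which proves $b\ge0$.

If the sign $+$ occurs, then Allard's theorem shows that the regular part of $T_j$ contains a copy of a neighbourhood of the zero section in $\mathbf H\times\mathbb R^k$. This contradicts (S). ∎

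## 6. The thin obstacle problem

In this section the blow-up sequence satisfies (M). Since $\Phi$ is exact, (M) gives
$$\mathcal D(T_j;B_R)\le\mathcal D(T_j';B_R)+o(E_j^2) \tag{6.1}$$
for competitors $T_j'$ of bounded mass that differ from $T_j$ in a compact subset of $B_R$, where $R<1$.

**Lemma 6.1.** *Let $s:\mathbb R^k\to[0,1]$ and $\beta:\mathbb R^k\to[0,\infty)$ be smooth. Suppose that $1-s$ has compact support in $B_1'$, and that $\beta$ is supported in the interior of $\{s=0\}$. Let $\chi,h$ be $C^1$ functions of $(r,y)$ such that $1-\chi$ and $h$ have compact support in $B_1^+\cup B_1'$, and*
$$\chi=s^{5/2},\qquad h=\beta^{5/2}\qquad\text{for small }r .$$
*Then $\int\big(|\nabla(\chi v+h)|^2-|\nabla v|^2\big)\ge0$.*

*Proof.* Fix a small $\sigma>0$. We write $o_\sigma$ for any quantity whose upper limit as $j\to\infty$ tends to zero as $\sigma\to0$. All modifications and integrals below are confined to a fixed ball $B_R$ with $R<1$.

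**Step 1: preparation near $r=2\sigma$.** Put $v_\sigma(y)=\sigma^{-1}\int_\sigma^{2\sigma}v\,dr$. Let $\zeta_\sigma=\zeta_1(y)\zeta_2(r/\sigma)$, where $\zeta_1\in C_c^\infty(B_1')$ equals one on $\operatorname{spt}(1-s)$, and $\zeta_2\in C_c^\infty((1,3))$ has $\zeta_2(2)=1$. Replace $u_j$ by
$$\hat u_j=u_j+\zeta_\sigma(E_jv_\sigma\mathfrak n-u_j),$$
and call the resulting cycle $\hat T_j$. Then $\hat u_j/E_j$ converges to $\hat w=\hat v\mathfrak n+\hat w'$, where
$$\hat v=v+\zeta_\sigma(v_\sigma-v),\qquad\hat w'=(1-\zeta_\sigma)w'.$$
The Poincaré inequality in $r$ shows that $\hat v\to v$ in $H^1$ as $\sigma\to0$. With Lemma 2.2(3) and (4.3), it follows that
$$\int_{\sigma<r<3\sigma}\Big(\mathcal Q(w)+\mathcal Q(\hat w)+\mathcal Q(\hat w')+|\hat w|^2+r^2|\nabla\hat w|^2\Big)=o_\sigma. \tag{6.2}$$

**Step 2: shrinking the core.** Let $U_j$ and $\hat U_j$ be the parts of $T_j$ and $\hat T_j$ that remain after removing the graphs over $\{r\ge2\sigma\}$. By Proposition 4.1 and (6.2),
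$$\mathcal D(\hat U_j)\le\mathcal D(U_j)+o_\sigma E_j^2\le CE_j^2,\qquad\int|x^\perp|^2\,d\|\hat U_j\|=o_\sigma E_j^2 .$$
Since $r\le3\sigma$ on $\hat U_j$, Lemma 3.3 gives
$$\mathcal D(F_{s\#}\hat U_j)\le\mathcal D(U_j)+o_\sigma E_j^2. \tag{6.3}$$

**Step 3: the collar.** Over the region $\{2\sigma s(y)<r<2\sigma\}$ of $\mathbf C_0$, attach the graph of $E_js^{5/2}v_\sigma\mathfrak n$. Because $\mathfrak n$ has degree $-\frac32$, the inner boundary of this graph cancels the boundary of $F_{s\#}\hat U_j$ over $\{s\neq1\}$.

On this region $s/r\le1/(2\sigma)$. So the section satisfies $|u|/r+|\nabla u|\le C_\sigma E_j$, uniformly up to $\{s=0\}$. By (4.3), the deficit of the graph is at most
$$CE_j^2\,\sigma\int|\nabla_y(s^{5/2}v_\sigma)|^2\,dy+C_\sigma E_j^3=o_\sigma E_j^2. \tag{6.4}$$
The last step uses the bound $\sigma\int(v_\sigma^2+|\nabla v_\sigma|^2)\,dy\le\int_{r<2\sigma}(v^2+|\nabla v|^2)$.

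**Step 4: inserting necks.** Over the interior of $\{s=0\}$, the current constructed so far equals $\mathbf C_0$ for $r<2\sigma$. Put $\epsilon(y)=E_j^{2/5}\beta(y)$. Where $\beta>0$, replace this part by the corresponding part of $\{(\epsilon(y)x,y):x\in\mathbf H\}$.

No boundary is created along $\partial\{\beta>0\}$. To see this, split $\mathbf H$ into a compact part $\mathbf H^\circ$ and a graph over $\{r\ge R_0\}$. The family is then the sum of $F_{\epsilon\#}(\mathbf H^\circ\times\mathbb R^k)$ and a Lipschitz graph over $\{r>R_0\epsilon(y)\}$, whose defining section is zero where $\epsilon=0$. Their boundaries cancel.

Since $\int_{\mathbf H\cap B_t}|x^\perp|^2\le Ct$, Lemma 3.3 bounds the deficit of the inserted piece by
$$C\int\epsilon^4|\nabla\epsilon|^2\,\frac\sigma\epsilon\,dy=C\sigma E_j^2\int\beta^3|\nabla\beta|^2\,dy=o_\sigma E_j^2. \tag{6.5}$$
Near $r=2\sigma$, this piece is the graph of $E_j\beta^{5/2}\mathfrak n+O(E_j^2)$ in $C^1$.

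**Step 5: the outer region.** Over $\{r\ge2\sigma\}$ use the graph of
$$\hat u_j+E_j\big((\chi-1)\hat v+h\big)\mathfrak n,$$
corrected near $r=2\sigma$ by the $O(E_j^2)$ term of Step 4. For small $\sigma$ this matches the inner pieces, and it equals $u_j$ outside a compact set. We have thus constructed a competitor $T_j'$.

The outer section, divided by $E_j$, converges to $(\chi\hat v+h)\mathfrak n+\hat w'$. Combining (4.3) with (6.1)–(6.5) and letting $j\to\infty$ gives
$$0\le\frac{|M|}2\int_{r>2\sigma}\big(|\nabla(\chi\hat v+h)|^2-|\nabla v|^2\big)+o_\sigma .$$
Now let $\sigma\to0$. ∎

*Proof of Theorem 1.4.* By §4 and Proposition 5.3, it remains to show that under (M) the function $v$ minimizes the Dirichlet integral among functions with nonnegative trace.

Let $\tilde v$ be such a function, with $\tilde v-v$ compactly supported in $B_R^+\cup B_R'$ for some $R<1$. The set $\Gamma=\{r=0,\ |y|=R\}$ has codimension two. Let $\varrho$ be the distance to $\Gamma$. The logarithmic Hardy inequality shows that $\tilde v^2/(\varrho\log\varrho)^2$ is integrable near $\Gamma$.

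Choose a smooth $f:\mathbb R\to[0,1]$ equal to one on $(-\infty,0]$ and zero on $[1,\infty)$. Near $\Gamma$ put
$$\chi_i=f\big(\log\log(1/\varrho)-i\big)^{5/2},$$
and extend $\chi_i$ by one. Then $\chi_i\tilde v\to\tilde v$ in $H^1$.

Fix a large $i$. Let $s=\chi_i(0,y)^{2/5}$ for $|y|\ge R$, and $s=0$ for $|y|\le R$. Choose a corresponding $\chi$ as in Lemma 6.1. The function $\chi_i\tilde v-\chi v$ has compact support. Its trace is nonnegative and compactly supported in $B_R'$.

By mollification, this trace is an $H^{1/2}$ limit of smooth nonnegative functions $b_1$ compactly supported in $B_R'$. Each $b_1$ is a $C^1$ limit of functions $\beta^{5/2}$: take $\beta=\zeta\,(b_1+\epsilon)^{2/5}$ with a cutoff $\zeta$ equal to one on $\operatorname{spt}b_1$. Hence $\chi_i\tilde v-\chi v$ is an $H^1$ limit of functions $h$ allowed in Lemma 6.1. It follows that
$$\int\big(|\nabla(\chi_i\tilde v)|^2-|\nabla v|^2\big)\ge0 .$$
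Let $i\to\infty$. ∎

## 7. Uniqueness of tangent cones

We recall the basic theory of the thin obstacle problem ([3], [16, Chapter 9]). Solutions are locally $C^{1,1/2}$ up to $\{r=0\}$, with bounds in terms of their $L^2$ norms. For $v\not\equiv0$ put
$$h_v(t)^2=t^{-k}\int_{\partial B_t\cap\{r>0\}}v^2 .$$
Almgren's frequency $th_v'/h_v$ is nonnegative and nondecreasing. It is constant on an interval only if $v$ is homogeneous.

By Franceschini–Savin [9], *no nonzero solution is homogeneous of degree $\lambda\in(2,3)$.* We include a short proof of this case. The average $\bar v$ of such a solution over $O(k)$ is harmonic and is determined by its values on $\{y=0\}$. So it is a multiple of
$$P(r,y)=\int_{\mathbb S^{k-1}}\operatorname{Re}(r+\sqrt{-1}\,y\cdot\omega)^\lambda\,d\omega .$$
On $\{r=0\}$, the functions $P$ and $P_r$ have the signs of $\cos\frac{\lambda\pi}2$ and $\sin\frac{\lambda\pi}2$. Both are negative. Since $\bar v\ge0\ge\bar v_r$ there, $\bar v=0$. Hence $v=v_r=0$ on $\{r=0\}$, and so $v=0$.

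**Lemma 7.1.** *Let $0<\mu_1<\mu_*$ and $0<\mu_1'<\frac12$. There is $C$ such that every blow-up $w$ of admissible cycles satisfies*
$$\mathbf E(w,\theta)\le C\theta^{\mu_1}\mathbf E(w,1)+C\theta^{\mu_1'}\mathbf E(w,\theta^2)\qquad\text{for all }\theta\in(0,1).$$

*Proof.* By Lemma 2.2,
$$\mathbf E(w,t)^2=E(v\mathfrak n,t)^2+\sum_\gamma c_\gamma t^{2\gamma-2},$$
where $c_\gamma\ge0$, and $\gamma=0$ or $\gamma\ge1+\mu_*$. Each term of the sum satisfies the squared form of the inequality. So it suffices to treat $v\mathfrak n$. With $\tilde h(t)=t^{-5/2}h_v(t)$,
$$E(v\mathfrak n,t)^2=|M|\int_0^1s^{k+5}\,\tilde h(st)^2\,ds. \tag{7.1}$$

Under (S), the odd reflection of $v$ is harmonic. Then $\tilde h^2$ is a sum of nonnegative multiples of $t^{2j-5}$ with $j\in\mathbb N$, and the inequality again holds term by term.

Under (M), we may assume $v\not\equiv0$. The function $\mathfrak s(t)=t\tilde h'/\tilde h$ is the frequency minus $\frac52$, so it is nondecreasing. We claim that the set where $-\mu_1'\le\mathfrak s\le\mu_1$ has logarithmic length at most a constant $\ell_0$ independent of $v$.

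Otherwise there are solutions $v_i$ and intervals $[t_i/4,t_i]$ on which the frequency lies in $[\frac52-\mu_1',\frac52+\mu_1]$ and has oscillation tending to zero. After rescaling and normalizing, a subsequence converges to a nonzero homogeneous solution of degree in $(2,3)$. This is impossible, which proves the claim.

If $\mathfrak s(\theta t)\le-\mu_1'$, monotonicity gives $\tilde h(\theta t)\le\theta^{\mu_1'}\tilde h(\theta^2t)$. Otherwise $\mathfrak s>-\mu_1'$ on $[\theta t,t]$, and the claim gives $\tilde h(\theta t)\le e^{\ell_0}\theta^{\mu_1}\tilde h(t)$. Integrating by means of (7.1) finishes the proof. ∎

**Proposition 7.2.** *Let $0<\mu<\mu_*$ and $0<\mu'<\frac12$. There are $\theta\in(0,\frac12)$ and $\epsilon>0$ such that every admissible $\Lambda$-cycle in $B_1$ with (2.1), $\Lambda\le\epsilon$ and $\mathbf E(T,1)\le\epsilon$ satisfies*
$$\mathbf E(T,\theta)\le\max\Big\{\theta^\mu\,\mathbf E(T,1),\ \ \theta^{\mu'}\mathbf E(T,\theta^2),\ \ (\Lambda/\epsilon)^{1/2}\Big\}. \tag{7.2}$$

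*Proof.* Choose $\mu_1\in(\mu,\mu_*)$ and $\mu_1'\in(\mu',\frac12)$. With $C$ from Lemma 7.1, choose $\theta$ so that $C\theta^{\mu_1-\mu}+C\theta^{\mu_1'-\mu'}<1$.

Suppose that (7.2) fails for cycles $T_j$ with $\epsilon_j\to0$. Rotate so that $E(T_j,1)=\mathbf E(T_j,1)$, and put $E_j=\mathbf E(T_j,\theta)$. After passing to a subsequence and possibly reversing orientations, this is a blow-up sequence whose members all satisfy (M) or all satisfy (S). By (4.2),
$$\mathbf E(w,\theta)=1,\qquad\mathbf E(w,1)\le\theta^{-\mu},\qquad\mathbf E(w,\theta^2)\le\theta^{-\mu'} .$$
This contradicts Lemma 7.1. ∎

**Proposition 7.3.** *For $0<\mu<\mu_*$ there is $\epsilon_0>0$ with the following property. Let $T$ be an admissible $\Lambda$-cycle in $B_1$ with density at least $\Theta_0$ at the origin, and suppose*
$$\Theta_T(1)\le\Theta_0+\epsilon_0,\qquad\mathbf E(T,1)+\Lambda\le\epsilon_0 .$$
*Then there is $Q\in O(N)$ such that*
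$$E(Q_\#T,t)\le Ct^\mu\big(\mathbf E(T,1)+\Lambda^{1/2}\big)\qquad\text{for }0<t\le1 .$$

*Proof.* Take $\theta,\epsilon$ from Proposition 7.2 with $\mu'=\frac14$. The monotonicity formula gives $|\Theta_T(t)-\Theta_0|\le C\epsilon_0$ for all $t\le1$. So (2.1) holds at every scale.

We first show that, for small $\epsilon_0$,
$$\mathbf E(T,t)\le\epsilon\qquad\text{for all }t\le1. \tag{7.3}$$
Otherwise take counterexamples $T_j$ with $\epsilon_0=1/j$. Since $\mathbf E(T,t)\le2^{(n+2)/2}\mathbf E(T,t')$ for $t\le t'\le 2t$, there are $t_j\to0$ with $c\epsilon\le\mathbf E(T_j,t_j)\le\epsilon$.

The mass ratios of $(T_j)_{t_j}$ tend to $\Theta_0$ at all radii. So their mass measures subconverge to that of a cone. Hence $\mathbf E(T_j,t_j)$, $\mathbf E(T_j,\theta t_j)$ and $\mathbf E(T_j,\theta^2t_j)$ have a common positive limit. This contradicts (7.2) and proves (7.3).

Now suppose that, for some $t$,
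$$\mathbf E(T,\theta t)>\max\big\{\theta^\mu\mathbf E(T,t),\ (t\Lambda/\epsilon)^{1/2}\big\}. \tag{7.4}$$
Then (7.2) gives $\mathbf E(T,\theta^2t)\ge\theta^{-\mu'}\mathbf E(T,\theta t)$, so (7.4) also holds at $\theta t$. By induction $\mathbf E(T,\theta^it)\to\infty$, contrary to (7.3).

Thus (7.4) never holds. Since $\mu<\frac12$, iteration gives
$$\mathbf E(T,t)\le Ct^\mu\big(\mathbf E(T,1)+\Lambda^{1/2}\big).$$
By (F2), the optimal cylinders at the scales $2^{-i}$ and $2^{-i-1}$ differ by a rotation of size at most $C\mathbf E(T,2^{-i})$. These sizes are geometrically summable, and the limit gives $Q$. ∎

*Proof of Theorems 1.1 and 1.2.* The density of $T$ at $Z$ is $\Theta_0$. Along a sequence of scales, $T$ is arbitrarily close to $Z+\mathbf C_0$. So Proposition 7.3 applies at $Z$ at some small scale. By (F1), the rescalings of $T$ at $Z$ converge to a single rotation of $\mathbf C_0$. This must be $\mathbf C_0$ itself, and Theorem 1.1 follows.

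The same hypotheses hold, at one fixed scale, at every point $Y$ near $Z$ of density at least $\Theta_0$. These points form a relatively closed set. Each has a unique tangent cone $\mathbf C_Y$, which is a rotation of $\mathbf C_0$, and the decay estimate is uniform in $Y$. Let $P_Y$ be the spine of $\mathbf C_Y$.

For two such points $Y,Y'$, apply (F2) to $Y+\mathbf C_Y$ and $Y'+\mathbf C_{Y'}$ in the ball of radius $4|Y-Y'|$ about $Y$. This gives
$$|P_Y-P_{Y'}|\le C|Y-Y'|^\mu,\qquad\operatorname{dist}(Y'-Y,P_Y)\le C|Y-Y'|^{1+\mu}.$$
Near $Z$ the set is therefore a graph over a closed subset of $P_Z$, and it satisfies the hypotheses of Whitney's $C^{1,\mu}$ extension theorem. This proves Theorem 1.2. ∎

*Proof of Theorem 1.3.* Here $\Lambda=0$, $\Theta_T(t)\to\Theta_0$ as $t\to\infty$, and $\liminf_{t\to\infty}\mathbf E(T,t)=0$. Apply Proposition 7.2 with the given $\mu'$ and any $\mu\in(0,\mu_*)$.

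If $\mathbf E(T,t)>\epsilon$ for arbitrarily large $t$, there are $t_j\to\infty$ with $c\epsilon\le\mathbf E(T,t_j)\le\epsilon$. The rescalings at these scales subconverge to a cone, which contradicts (7.2) as before. So $\mathbf E(T,t)\le\epsilon$ for all large $t$.

Suppose $\mathbf E(T,t)>\theta^{\mu'}\mathbf E(T,\theta t)$ for some large $t$. Then (7.2) gives $\mathbf E(T,t/\theta)\ge\theta^{-\mu}\mathbf E(T,t)$, and the supposition also holds at $t/\theta$. This makes $\mathbf E$ unbounded, which is impossible.

Hence $\mathbf E(T,t)\le\theta^{\mu'}\mathbf E(T,\theta t)$ for all large $t$, and $\mathbf E(T,t)=O(t^{-\mu'})$. By (F2) the optimal cylinders converge at the same rate, and their limit is $\mathbf C_0$. ∎
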